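\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Presentations with two generators and three relators]
{On the triviality problem for presentations with two generators and three relators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether a presentation
$\langle y, h \, \| \, V_1, V_2, V_3 \rangle$ defines the trivial group. Thus the
triviality problem is unsolvable for presentations that have just one relator more
than a balanced presentation. The same construction embeds every finitely presented
group in a group with two generators and three relators. It also shows that
$S^2 \times S^2$ cannot be recognized up to homeomorphism.
\end{abstract}
\maketitle

Let $G$ be a group with a finite presentation
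\begin{equation}\label{gen}
G = \langle x_1, \dots, x_\nu \ \| \ V_1, \dots, V_{\nu+e} \rangle .
\end{equation}
If $e<0$, then $G$ is infinite. If $e=0$, the presentation is called balanced.
Balanced presentations of the trivial group are central both to the Andrews--Curtis
conjecture \cite{AC65} and to Whitehead's asphericity question \cite{W41}. For
example, the LOT-presentations
\begin{equation}\label{lot}
\langle x_1, \dots, x_\nu \ \| \ U x_i U^{-1} = x_{i+1}, \ i=1,\dots,\nu-1 \rangle ,
\end{equation}
which Ivanov \cite{I02} proved aspherical, become balanced presentations of the
trivial group when the relator $x_1$ is added. An old problem of Magnus
\cite[Problem 1.12]{KN} asks whether balanced presentations of the trivial group can
be recognized by an algorithm.

By the theorems of Novikov, Boone, Adian and Rabin (see \cite[Ch.~IV]{LS77}), the word
problem and the triviality problem are unsolvable in general. For presentations with
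few relators, the best results known to me are the following.

\begin{enumerate}
\item[(C1)] The triviality problem for presentations \eqref{gen} is unsolvable for
$e=12$ (see Gordon \cite{G21}), for $e=9$ (Tancer \cite{T23}), and for $e=7$ (Kegel,
Li and Ren \cite{KLR26}). Consequently, a connected sum of that many copies of
$S^2\times S^2$ cannot be recognized up to homeomorphism.

\item[(C2)] There are groups with unsolvable word problem that have $12$ relators
(Borisov \cite{B69}) and $9$ relators \cite{KLR26}.
\end{enumerate}

We settle the triviality problem for every $e \ge 1$, which leaves only the case of
Magnus, and we bring the number of relators in (C2) down to three.

\begin{Thm}
There is an algorithm which, given a finite presentation of a group $A$ and a word $W$
in its generators, writes down a presentation
$G = \langle y, h \ \| \ V_1, V_2, V_3 \rangle$ with the following properties.
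\begin{enumerate}
\item[(a)] The group $G$ is trivial if and only if $W=1$ in $A$.
\item[(b)] If $W \ne 1$ in $A$ and $H_1(A,\Z)=H_2(A,\Z)=0$, then $A$ embeds in $G$.
\end{enumerate}
\end{Thm}

\begin{Cor}
\begin{enumerate}
\item[(i)] For all $\nu \ge 2$ and $e \ge 1$, the triviality problem for presentations
\eqref{gen} is unsolvable. It is unsolvable already for the presentations obtained by
adding two relators to one fixed presentation \eqref{lot} with $\nu=2$.
\item[(ii)] Every finitely presented group embeds in a group with two generators and
three relators. In particular, some such group has unsolvable word problem.
\item[(iii)] No algorithm decides whether a quadruple of words in
$y^{\pm1}, h^{\pm1}$ can be turned into $(y,h,1,1)$ by Andrews--Curtis moves.
\item[(iv)] No algorithm decides whether a closed triangulated $4$-manifold is
homeomorphic to $S^2 \times S^2$.
\end{enumerate}
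\end{Cor}

The method falls one relator short of Magnus' problem. It also leaves open the word
problem for two-relator groups, and it proves nothing new about the asphericity of
LOT-presentations.

The plan is as follows. The first two relators force $y$ and $h$ to have finite
order. The third relator is a long product, and for each factor that we wish to
extract there is a power of $y$ that moves this factor and commutes with all the
others. In this way one relator is made to carry all the relators of $A$.

Several ingredients have older sources. Baumslag \cite{B72} obtained many relations
from the conjugates of a single one. Elements of coprime orders were used to save
relators by Hog-Angeloni, Lustig and Metzler \cite{HLM85}, and both devices occur in
short presentations of finite simple groups \cite{GKKL11}. The use of wreath products
in Lemma~\ref{L4} follows B.\,H.~Neumann and H.~Neumann \cite{NN59}. Making the whole
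group collapse when a test word vanishes is the idea of Adian and Rabin.

We write $a^b = b^{-1}ab$ and $[a,b]=a^{-1}a^b$.
\medskip

{\em Proof of Theorem.} Let
$A = \langle a_1, \dots, a_r \ \| \ R_1, \dots, R_s\rangle$, where $r,s \ge 1$. We
begin by choosing some integers. They depend only on $r$ and $s$, and they can be
found by a finite search.

Put $J=\{2,4,8,\dots,2^{4r+4}\}$ and $m=2s|J|$. List the elements of $J$ as $j(i,c)$,
where $0\le i\le r$ and $1\le c\le 4$. Choose $T \ge 2^{4r+5}$ so large that the
interval $(T,2T)$ contains distinct primes $p_0,p_1,\dots,p_m$, and put
$$
N=p_0p_1\cdots p_m, \quad D=2^N-1, \quad n=D^3, \quad \ell_k=2^{p_k}-1, \quad
L=\ell_1\cdots\ell_m .
$$
A prime divisor of $D$ is congruent to $1$ modulo $2p_k$ for some $k$, so it exceeds
$2T$. Hence $\gcd(N,D)=1$. The numbers $\ell_k$ are pairwise coprime divisors of $D$.
Since $D/\ell_k\equiv N/p_k \pmod{\ell_k}$, we also have $\gcd(\ell_k,D/\ell_k)=1$.
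Thus $D=\ell_0LD'$ with $D'$ coprime to $\ell_0L$.

By Bang's theorem \cite{Z92}, for every $L \ne 1,6$ there is a prime $q$ such that $2$
has multiplicative order exactly $L$ modulo $q$. Fix such a prime. As $q>L>2T$ and
$L$ does not divide $N$, the prime $q$ does not divide $2ND$.

For $0\le k\le m$, choose positive integers $c_k$ and $i_k$ with
\begin{gather*}
c_k\equiv 1 \pmod{\ell_k^4}, \qquad c_k\equiv 0 \pmod{(D/\ell_k)^4}, \\
i_k\equiv 1 \pmod{p_k}, \qquad i_k\equiv 0 \pmod{Nn/p_k},
\end{gather*}
and put $M=c_0+\dots+c_m$ and $\mu_k=2^{i_k}$. Then $M\equiv1\pmod{(\ell_0L)^4}$, and
$M$ is divisible by $(D')^4$. Three applications of the binomial formula give
\begin{equation}\label{bin}
(1+d)^{d^3}\equiv 1+d^4 \pmod{d^5} \qquad\text{for odd } d>0 .
\end{equation}
If $j\ne k$, then $p_j\ell_j^3$ divides $i_k$. Therefore
\begin{equation}\label{mu}
\mu_k\equiv 2 \pmod{\ell_k}, \qquad \mu_k\equiv 1\pmod{\ell_j^4} \quad (j\ne k).
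\end{equation}

Now define the following words in $y^{\pm1},h^{\pm1}$:
\begin{gather*}
t=y^{4q}, \quad z=y^{2qN}, \quad u=y^{4N}, \quad v=u^n, \quad \tau_k=t^{i_k}, \\
\theta=h^z, \quad g=h^M, \quad g_k=g^{c_k}, \quad
v_j=v^{\,g_0\tau_0^{\,j}} \quad (0\le j<p_0), \\
\alpha_i=\big[\,v_{j(i,1)}^{-1}v_{j(i,2)},\ v_{j(i,3)}^{-2}v_{j(i,4)}^{2}\,\big]
\quad (0\le i\le r), \\
\rho_l=R_l(\alpha_1,\dots,\alpha_r) \quad (1\le l\le s), \\
w_0=[\,W(\alpha_1,\dots,\alpha_r),\alpha_0\,], \qquad
w=w_0\,w_0^{\tau_0}\cdots w_0^{\tau_0^{p_0-1}} .
\end{gather*}
Let $S_1,\dots,S_m$ be the list made up of the consecutive pairs
$\rho_l^{-1},\ \rho_l^{\,v_j}$, one pair for each $l\le s$ and each $j\in J$. The group
$G$ has generators $y,h$ and the three defining relations
\begin{gather}
h^t=h^2, \label{r1}\\
(u^g)^\theta=(u^g)^2, \label{r2}\\
(yw)^3y^{-2}\,S_1^{\,g_1}S_2^{\,g_2}\cdots S_m^{\,g_m}=1 . \label{r3}
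\end{gather}
The equalities in Lemmas \ref{L1}--\ref{L3} hold in $G$. Since $z$ commutes with $t$,
relation \eqref{r1} gives $\theta^t=\theta^2$.

\begin{Lem}\label{L1}
We have $t^{Nn}=1$, \ $h^{2^{Nn}-1}=1$, and $g^{(\ell_0L)^4}=1$.
\end{Lem}

\begin{proof}
Put $\zeta=t^N=u^q$ and $E=2^N=D+1$. The conjugates of $h$ by the powers of $t$
generate a subgroup $B$ which is an increasing union of cyclic groups. So $B$ is
abelian, and $b^\zeta=b^E$ for all $b\in B$. Consider the elements
$$
\eta=\zeta^g=\zeta g^{-D}, \qquad \eta_1=\eta^\zeta=\zeta g^{-DE}=\eta\, g^{-D^2},
\qquad c=[\eta_1,\eta]=g^{-D^3}.
$$
The $q$th power of \eqref{r2} reads $\eta^\theta=\eta^2$. Put
$\Theta=\theta^\zeta=\theta^E$. Then $\eta^\Theta=\eta^{2^E}$, and conjugating
$\eta^\theta=\eta^2$ by $\zeta$ gives $\eta_1^\Theta=\eta_1^2$. Hence
$c^\Theta=[\eta_1^2,\eta^{2^E}]$. This element lies in $B$, because
$\langle\zeta\rangle B/B$ is cyclic.

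Conjugating $c^{\eta_1}=c^E$ by $\Theta$, we see that $\eta_1^2$ conjugates
$c^\Theta$ to its $E$th power. But $\eta_1^2$ conjugates every element of $B$ to its
$E^2$th power. Therefore $c^{ED}=1$. As $c^{ED}=(c^D)^\zeta$, we get $c^D=1$, that is,
$g^{D^4}=1$.

By \eqref{bin}, $E^n\equiv1\pmod{D^4}$, so $\zeta^n$ commutes with $g$. Thus
$\eta^n=\zeta^n$, and $(\zeta^n)^\theta=\zeta^{2n}$. On the other hand,
$\theta^\zeta=\theta^E$ gives $(\zeta^n)^\theta=\zeta^n\theta^{1-E^n}$. So $\zeta^n$
is a power of $\theta$. It therefore commutes with $\theta$, which yields
$\zeta^{2n}=\zeta^n$ and $\zeta^n=1$. This is the first equality, and the second one
follows from \eqref{r1}.

By \eqref{bin} again, $E^n-1=D^4d$ with $d\equiv1\pmod D$. Hence the order of
$h^{D^4}$ is coprime to $D$. The element $g^{(\ell_0L)^4}$ is a power of $h^{D^4}$,
since $(D')^4$ divides $M$. Its order also divides $D^4$. So it is trivial.
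\end{proof}

It follows from Lemma~\ref{L1} that
$$
v^q=1, \qquad \tau_k^{p_k}=1, \qquad g=g_0g_1\cdots g_m, \qquad g_k^{\ell_k^4}=1 .
$$
Conjugation by $\tau_k$ raises $h$ and $\theta$ to the power $\mu_k$. By \eqref{mu},
$\tau_k$ commutes with $g_j$ for $j\ne k$, and $\mu_k-1$ is coprime to the order of
$g_k$.

Let $X$ be the subgroup of $G$ generated by all the $v_j$. Conjugation by $\tau_0$
permutes the $v_j$ cyclically, so $w\in X$, and clearly $S_k\in X$. For $k\ge1$ the
element $\tau_k$ commutes with $y$ and $g_0$, hence with every element of $X$.

\begin{Lem}\label{L2}
There is an automorphism $\sigma$ of $X$ with $\sigma(v_j)=v_j^2$ for all $j$. If
$1\le k\le m$ and $S\in X$ commutes with $g_k$, then $S$ is fixed by the automorphism
$\sigma_k=\sigma^{\mu_k(\mu_k-1)}$.
\end{Lem}

\begin{proof}
Put $f=g_1\cdots g_m$, so that $v^g=v_0^f$. Raise \eqref{r2} to the power $n$ and
conjugate by $\tau_0^{\,j}$, which commutes with $f$. We find that
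$\theta^{\mu_0^j}$ conjugates $v_j^f$ to its square.

The number $2^{Nn}-1$ is an odd multiple of $L$ and of the order of $\theta$. Choose
$b>0$ with $b\mu_0^j\equiv1\pmod{2^{Nn}-1}$. Then $\theta=(\theta^{\mu_0^j})^b$, and
$b\equiv1\pmod L$ by \eqref{mu}. Hence $2^b\equiv2\pmod q$, and so $\theta$ itself
conjugates $v_j^f$ to its square. As $q$ is odd, conjugation by $f\theta f^{-1}$ is
the required automorphism $\sigma$.

Now fix $k\ge1$ and write $\mu=\mu_k$. For every $S\in X$ and $b\ge0$ we have
$(S^f)^{\theta^b}=\sigma^b(S)^f$. Conjugating this by $\tau_k^a$, where $a\ge0$, gives
\begin{equation}\label{act}
\big(S^{f^{\mu^a}}\big)^{\theta^{b\mu^a}}=\sigma^b(S)^{f^{\mu^a}} .
\end{equation}
Put $\delta=f^{\mu-1}=g_k^{\mu-1}$ and suppose that $S$ commutes with $g_k$. Then
$$
S^f=S^{f^\mu} \qquad\text{and}\qquad S^{f^\mu}=S^{f^{\mu^2}} .
$$
Conjugate the first equality by $\theta^{\mu^2}$ and the second by $\theta^{\mu^3}$.
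By \eqref{act}, we obtain
$$
\sigma^{\mu^2}(S)=\sigma^\mu(S)^{\delta} \qquad\text{and}\qquad
\sigma^{\mu^2}(S)=\sigma^\mu(S)^{\delta^\mu}.
$$
Hence $\sigma^\mu(S)$ commutes with $\delta^{\mu-1}$. Since $\mu-1$ is coprime to the
order of $\delta$, it commutes with $\delta$. Therefore
$\sigma^{\mu^2}(S)=\sigma^\mu(S)$, as required.
\end{proof}

\begin{Lem}\label{L3}
Each $\rho_l$ commutes with each of $\alpha_0,\dots,\alpha_r$, and $(yw)^3=y^2$.
\end{Lem}

\begin{proof}
Let $1\le k\le m$. The element $\tau_k$ commutes with $(yw)^3y^{-2}$ and with all the
factors $S_j^{\,g_j}$, $j\ne k$, of \eqref{r3}. So it commutes with the remaining
factor too, that is, $S_k^{\,g_k^{\mu_k}}=S_k^{\,g_k}$. Thus $S_k$ commutes with
$g_k^{\mu_k-1}$, and hence with $g_k$. By Lemma~\ref{L2}, $\sigma_k(S_k)=S_k$.

We have $\sigma_k(v_j)=v_j^{e_k}$ with $e_k=2^{\mu_k(\mu_k-1)}$. By \eqref{mu}, the
exponent $\mu_k(\mu_k-1)$ is congruent to $2$ modulo $\ell_k$, so it is not divisible
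by $L$. Hence $e_k\not\equiv1\pmod q$.

Consider one of the pairs $S_k=\rho^{-1}$, $S_{k+1}=\rho^{\,x}$, where $\rho=\rho_l$
and $x=v_j$, $j\in J$. Write $e=e_k$ and $e'=e_{k+1}$. The automorphism $\sigma_k$
fixes $\rho$, so $\sigma_k(\rho^{\,x})=\rho^{\,x^e}$. The automorphism $\sigma_{k+1}$
commutes with $\sigma_k$ and fixes $\rho^{\,x}$, so it also fixes $\rho^{\,x^e}$.
These two fixed elements give
$$
\sigma_{k+1}(\rho)=\rho^{\,x^{1-e'}} \qquad\text{and}\qquad
\sigma_{k+1}(\rho)=\rho^{\,x^{e(1-e')}} .
$$
Hence $\rho$ commutes with $x^{(e-1)(1-e')}$. Since $x^q=1$ and $q$ is prime, $\rho$
commutes with $x$.

Thus each $\rho_l$ commutes with all $v_j$, $j\in J$, and so with all $\alpha_i$.
Moreover, $S_k^{\,g_k}=S_k$ for every $k$, and the two members of each pair cancel. So
\eqref{r3} reduces to $(yw)^3=y^2$.
\end{proof}

Suppose that $W=1$ in $A$. Then $W(\alpha_1,\dots,\alpha_r)$ is a product of
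conjugates of the $\rho_l^{\pm1}$ by words in $\alpha_1,\dots,\alpha_r$. By
Lemma~\ref{L3} it commutes with $\alpha_0$, so $w_0=1$ and $w=1$. Now $(yw)^3=y^2$
gives $y=1$, and \eqref{r1} gives $h=1$. Thus $G$ is trivial.

From now on we assume that $W\ne1$ in $A$. We will construct a group in which
relations \eqref{r1}--\eqref{r3} have a nontrivial solution.

Let $P$ be the free product of cyclic groups $\langle x_b\rangle$ of order $q$, where
$b\in\Z/\ell_0$. Let $\Phi$ be the group of all automorphisms $\gamma$ of $P$ of the
form
$$
\gamma(x_b)=x_{F(b)}^{\,e}, \qquad F(b)=2^ib+c,
$$
where $i\in\Z/p_0$, $c\in\Z/\ell_0$, and $e$ is a power of $2$ modulo $q$. We call $F$
the affine part of $\gamma$. The group $\Phi$ contains the automorphisms
$$
\lambda\colon x_b\mapsto x_{2b}, \qquad \varepsilon\colon x_b\mapsto x_{b+1}, \qquad
\bar\sigma\colon x_b\mapsto x_b^2 .
$$
Let $\bar\alpha_i$ and $\bar w_0$ be the elements of $P$ obtained from $\alpha_i$ and
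$w_0$ by writing $x_{2^j}$ in place of $v_j$. Put
$\bar w=\bar w_0\,\lambda(\bar w_0)\cdots\lambda^{p_0-1}(\bar w_0)$.

\begin{Lem}\label{L4}
There is a quotient $\bar X$ of $P$ by a $\Phi$-invariant normal subgroup with the
following properties. The map $a_i\mapsto\bar\alpha_i$, $1\le i\le r$, extends to an
embedding of $A$ in $\bar X$. In $\bar X$ the element $\bar w$ has infinite order, is
fixed by $\lambda$, and commutes with $x_0$.
\end{Lem}

\begin{proof}
Put $\Sigma=\{2^j : j\in J\}\subset\Z/\ell_0$, and note that $0\notin\Sigma$. We claim
that a map $F(b)=2^ib+c$ other than the identity sends at most one point of $\Sigma$
into $\Sigma$.

Indeed, let $F(2^a)=2^{a'}$ and $F(2^b)=2^{b'}$ with $a,b,a',b'\in J$ and $a\ne b$.
Then $2^{i+a}+2^{b'}\equiv2^{a'}+2^{i+b}\pmod{2^{p_0}-1}$. The residue of a sum of two
powers of $2$ determines the two exponents modulo $p_0$, as its binary expansion
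shows. Since $a\ne b$, we get $i+a\equiv a'$ and $i+b\equiv b'\pmod{p_0}$. As
$p_0>2^{4r+5}$, it follows that $a-b=a'-b'$. The elements of $J$ are powers of $2$, so
$a=a'$ and $b=b'$. Hence $i=0$ and $c=0$, which proves the claim.

Let $A_0=A*\langle a_0\rangle$, where $a_0$ has infinite order. Then $[W,a_0]$ has
infinite order in $A_0$. Let $A_1$ be the unrestricted wreath product of $A_0$ with
$\Z$, and identify $A_0$ with the group of constant functions. The commutator of the
function $k\mapsto a^k$ with a suitable generator of $\Z$ is the constant $a$. So we
can write $a_i=[b_i,b_i']$ with $b_i,b_i'\in A_1$, for $0\le i\le r$.

Let $A_2=A_1\wr\langle\omega\rangle$, where $\omega$ has order $q$, and identify $A_1$
with the factor of the base group at coordinate $0$. Define $\varphi\colon P\to A_2$
as follows. If $b\notin\Sigma$, then $\varphi(x_b)=1$. For each $i$, the four
generators $x_{2^{j(i,c)}}$, $c=1,2,3,4$, are sent to
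$\omega,\ \omega^{b_i},\ \omega,\ \omega^{b_i'}$ respectively.

Let $\gamma\in\Phi$ have exponent $e$ and affine part $F$. If $F$ is the identity,
then
$$
\varphi\gamma(\bar\alpha_i)=
\big[\,(b_i^{-1})^{\omega^e}b_i,\ ({b_i'}^{-1})^{\omega^{2e}}b_i'\,\big]
=[b_i,b_i']=a_i,
$$
because the coordinates $0$, $e$, $2e$ are distinct modulo $q$. If $F$ is not the
identity, then, by the claim, $\varphi\gamma$ kills at least three of the four letters
of $\bar\alpha_i$. One entry of the commutator then becomes trivial, and
$\varphi\gamma(\bar\alpha_i)=1$.

Let $\bar X$ be the quotient of $P$ by the intersection of the kernels of all
$\varphi\gamma$, $\gamma\in\Phi$. The formulas for $\varphi\gamma(\bar\alpha_i)$ show
that $a_i\mapsto\bar\alpha_i$ embeds $A$ in $\bar X$. They also show that
$$
\varphi\gamma(\bar w)=[W,a_0] \ \text{ if } F(0)=0, \qquad
\varphi\gamma(\bar w)=1 \ \text{ if } F(0)\ne0 .
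$$
Thus $\bar w$ has infinite order in $\bar X$. Replacing $\gamma$ by $\gamma\lambda$
does not change $F(0)$, so $\lambda(\bar w)=\bar w$ in $\bar X$. Finally,
$\varphi\gamma(x_0)=1$ when $F(0)=0$. So every $\varphi\gamma$ kills one of $\bar w$
and $x_0$, and these two elements commute in $\bar X$.
\end{proof}

Let $\Pi$ be the direct product of copies of $\bar X$ indexed by the elements $a$ of
$\Z/L$ and by additional symbols $a'$, one for each nonzero $a\in\Z/L$. We write
$\xi[a]$ and $\xi[a']$ for the copies of an element $\xi\in\bar X$. Let $a^*$ be the
inverse of $a$ modulo $L$ if $a$ is invertible, and let $a^*=0$ otherwise. Recall that
$\bar\sigma^L=1$. Define automorphisms $\bar t,\bar h,\bar z$ of $\Pi$, acting on the
right, by
\begin{align*}
\bar t &\colon\ \xi[a]\mapsto\lambda(\xi)[2a], &
\xi[a']&\mapsto\lambda(\xi)[(2a)'], \\
\bar h &\colon\ \xi[a]\mapsto\varepsilon(\xi)[a+1], &
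\xi[a']&\mapsto\bar\sigma^{a^*}(\xi)[a'], \\
\bar z &\colon\ \xi[0]\mapsto\xi[0], &
\xi[a]&\leftrightarrow\xi[a'] \quad (a\ne0).
\end{align*}
We have $\lambda\varepsilon\lambda^{-1}=\varepsilon^2$ and $2(2a)^*=a^*$, and
$\bar\sigma$ is central in $\Phi$. It follows that
$$
\bar h^{\bar t}=\bar h^2, \qquad \bar h^{\ell_0L}=\bar t^{\,N}=\bar z^2=1, \qquad
[\bar t,\bar z]=1 .
$$
Let $\Gamma_0$ be the semidirect product of $\Pi$ and
$\langle\bar t,\bar h,\bar z\rangle$. By Lemma~\ref{L4}, the elements $x_0[0]$,
$\bar z$, $\bar t$ and $\bar w[0]$ of $\Gamma_0$ commute pairwise. Choose $d_1,d_2$
with $2Nnd_1\equiv1\pmod q$ and $2qd_2\equiv1\pmod N$, and put
$Y=x_0[0]^{d_1}\,\bar z\,\bar t^{\,d_2}$. As $q$, $2$ and $N$ are pairwise coprime,
\begin{equation}\label{Y}
Y^{2q}=\bar t, \qquad Y^{qN}=\bar z, \qquad Y^{2N}\in\langle x_0[0]\rangle, \qquad
Y^{2Nn}=x_0[0].
\end{equation}
Let $d$ be the order of $Y$, which is finite. Then
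$\langle Y,\bar w[0]\rangle\cong\Z/d\times\Z$.

The group $C=\langle\bar y,\bar x \ \| \ \bar y^2=\bar x^3,\ \bar y^{2d}=1\rangle$ is
the free product of cyclic groups of orders $2d$ and $3d$, amalgamated along the
central subgroup $\langle\bar y^2\rangle$ of order $d$. The element
$\bar y^{-1}\bar x$ has infinite order in
$C/\langle\bar y^2\rangle\cong\Z/2*\Z/3$. Hence
$\langle\bar y^2,\bar y^{-1}\bar x\rangle\cong\Z/d\times\Z$. We can therefore form the
amalgamated free product $\Gamma$ of $\Gamma_0$ and $C$ with the identifications
$$
Y=\bar y^2, \qquad \bar w[0]=\bar y^{-1}\bar x .
$$
The group $\Gamma_0$ embeds in $\Gamma$.

We claim that $y\mapsto\bar y$, $h\mapsto\bar h$ defines a homomorphism $G\to\Gamma$.
By \eqref{Y}, the words $t$, $z$, $v$ take the values $\bar t$, $\bar z$, $x_0[0]$,
and the value of $u$ is a power of $x_0[0]$. In particular, \eqref{r1} holds.

Since $M\equiv1\pmod{\ell_0L}$, the value of $g$ is $\bar h$. So the value of $u^g$ is
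a power of $x_1[1]$. The value $\bar h^{\bar z}$ of $\theta$ acts on the factor
$\bar X[1]$ as $\bar\sigma$. Thus \eqref{r2} holds.

The congruences for $c_0$ and $i_0$ show that the values of $g_0$ and $\tau_0$ act on
$\bar X[0]$ as $\varepsilon$ and $\lambda$. Hence $v_j$, $\alpha_i$, $w$ take the
values $x_{2^j}[0]$, $\bar\alpha_i[0]$, $\bar w[0]$. By Lemma~\ref{L4}, all $\rho_l$,
and so all $S_k$, take the value $1$. Also $yw$ takes the value $\bar x$, and
$\bar x^3=\bar y^2$. Thus \eqref{r3} holds, and the claim is proved.

The image of $G$ in $\Gamma$ contains the element $\bar w[0]$ of infinite order.
Hence $G$ is nontrivial, and (a) is proved.

For (b), write $A=\mathcal F/\mathcal R$, where $\mathcal F$ is free on
$a_1,\dots,a_r$. By Lemma~\ref{L3}, the map $a_i\mapsto\alpha_i$ induces a
homomorphism $\mathcal F/[\mathcal F,\mathcal R]\to G$. If $H_1(A,\Z)=H_2(A,\Z)=0$,
then Hopf's formula shows that the natural map
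$[\mathcal F,\mathcal F]/[\mathcal F,\mathcal R]\to A$ is an isomorphism. We thus
obtain a homomorphism $A\to G$. Its composition with $G\to\Gamma$ is the embedding of
$A$ in $\bar X[0]$ given by Lemma~\ref{L4}, so it is injective. \qed
\medskip

{\em Proof of Corollary.} For (i), (iii) and (iv), fix a finite presentation of a
group $A$ with unsolvable word problem and let $W$ vary. By the Theorem, no algorithm
decides which of the resulting groups $G$ are trivial.

(i) Larger values of $\nu$ and $e$ are reached by adding new letters as both
generators and relators, and by repeating relators. For the second assertion, note
that \eqref{r1} does not depend on $W$. Put $x_1=y$ and $x_2=y^h$. Then \eqref{r1}
reads $h=x_2^{-4q}x_1^{4q}$. Eliminating $h$, we replace \eqref{r1} by the relation
$Ux_1U^{-1}=x_2$ with $U=x_1^{-4q}x_2^{4q}$.

(ii) Every finitely presented group embeds in a nontrivial finitely presented acyclic
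group \cite{BDM83}. Apply part (b) of the Theorem to this group and to a word $W$ that
is nontrivial in it.

(iii) Consider the quadruple $(V_1,V_2,V_3,1)$ formed from the relators
\eqref{r1}--\eqref{r3}. Andrews--Curtis moves preserve the normal closure of a tuple.
So if this quadruple can be turned into $(y,h,1,1)$, then $G$ is trivial.

Conversely, let $G$ be trivial. Multiplying the last entry by conjugates of the
$V_i^{\pm1}$, we can turn it into $y$. Using this entry, we delete all the letters
$y^{\pm1}$ from $V_1$, which leaves $h^{\pm1}$. The entries $V_2$ and $V_3$ can now be
turned into $1$, and further moves reorder the entries.

(iv) We follow Markov \cite{M58}. Embed the presentation complex $K$ of $G$ piecewise
linearly in $\mathbb R^5$, and let $Z$ be the boundary of a regular neighborhood of
$K$. A triangulation of $Z$ can be constructed effectively. The closed $4$-manifold
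$Z$ is spin, $\pi_1(Z)\cong G$, and $\chi(Z)=2\chi(K)=4$.

If $G$ is nontrivial, then $Z$ is not homeomorphic to $S^2\times S^2$. If $G$ is
trivial, then the intersection form of $Z$ is even, unimodular and of rank $2$, so it
is isomorphic to that of $S^2\times S^2$. By Freedman's theorem \cite{F82}, a closed
simply connected $4$-manifold with even intersection form is determined up to
homeomorphism by this form. Hence $Z$ is homeomorphic to $S^2\times S^2$. \qed

\begin{thebibliography}{GKKL11}

\bibitem[AC65]{AC65} J.\,J. Andrews and M.\,L. Curtis, {\em Free groups and
handlebodies}, Proc. Amer. Math. Soc. {\bf 16} (1965), 192--195.

\bibitem[B72]{B72} G. Baumslag, {\em A finitely presented metabelian group with a free
abelian derived group of infinite rank}, Proc. Amer. Math. Soc. {\bf 35} (1972),
61--62.

\bibitem[BDM83]{BDM83} G. Baumslag, E. Dyer and C.\,F. Miller III, {\em On the
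integral homology of finitely presented groups}, Topology {\bf 22} (1983), 27--46.

\bibitem[B69]{B69} V.\,V. Borisov, {\em Simple examples of groups with unsolvable word
problem}, Mat. Zametki {\bf 6} (1969), 521--532.

\bibitem[F82]{F82} M.\,H. Freedman, {\em The topology of four-dimensional manifolds},
J. Differential Geom. {\bf 17} (1982), 357--453.

\bibitem[G21]{G21} C.\,McA. Gordon, {\em On the homeomorphism problem for
$4$-manifolds}, New Zealand J. Math. {\bf 52} (2021), 821--826.

\bibitem[GKKL11]{GKKL11} R.\,M. Guralnick, W.\,M. Kantor, M. Kassabov and A. Lubotzky,
{\em Presentations of finite simple groups: a computational approach}, J. Eur. Math.
Soc. {\bf 13} (2011), 391--458.

\bibitem[HLM85]{HLM85} C. Hog-Angeloni, M. Lustig and W. Metzler, {\em Presentation
classes, $3$-manifolds and free products}, Lecture Notes in Math. {\bf 1167} (1985),
154--167.

\bibitem[I02]{I02} S.\,V. Ivanov, {\em On the asphericity of LOT-presentations of
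groups}, arXiv preprint, October 2002.

\bibitem[KLR26]{KLR26} M. Kegel, S.\,Y. Li and Q. Ren, {\em Small undecidable groups
and unrecognizable $4$-manifolds}, preprint, 2026.

\bibitem[KN]{KN} E.\,I. Khukhro and V.\,D. Mazurov (eds.), {\em Unsolved problems in
group theory. The Kourovka notebook}, arXiv:1401.0300.

\bibitem[LS77]{LS77} R.\,C. Lyndon and P.\,E. Schupp, {\em Combinatorial group theory},
Springer-Verlag, 1977.

\bibitem[M58]{M58} A.\,A. Markov, {\em Insolubility of the problem of homeomorphy},
Dokl. Akad. Nauk SSSR {\bf 121} (1958), 218--220.

\bibitem[NN59]{NN59} B.\,H. Neumann and H. Neumann, {\em Embedding theorems for
groups}, J. London Math. Soc. {\bf 34} (1959), 465--479.

\bibitem[T23]{T23} M. Tancer, {\em Simpler algorithmically unrecognizable
$4$-manifolds}, preprint, 2023.

\bibitem[W41]{W41} J.\,H.\,C. Whitehead, {\em On adding relations to homotopy groups},
Ann. of Math. {\bf 42} (1941), 409--428.

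\bibitem[Z92]{Z92} K. Zsigmondy, {\em Zur Theorie der Potenzreste}, Monatsh. Math.
Phys. {\bf 3} (1892), 265--284.

\end{thebibliography}

\end{document}
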